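\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\begin{center}
{\Large\bf Quasistatic crack growth in linearized elasticity:\\[3pt]
a short proof in every dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

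\begin{abstract}
Friedrich and Solombrino proved that the variational model of brittle fracture
admits a quasistatic evolution in planar linearized elasticity, with no
restriction on the cracks and no a priori bound on the displacements. We give a
short proof of their theorem, valid in every dimension $N\ge2$. The piecewise
Korn inequality, on which the original argument rests, is replaced by an
elementary separation theorem: the region where a $GSBD$ field is small can be
cut off from the region where it is much larger by a surface which, up to an
arbitrarily small area, lies in the jump set. Jump transfer and compactness both
follow from this one statement.
\end{abstract}

\tableofcontents

\section{Introduction}

In Griffith's theory \cite{Gr}, a crack advances when the elastic energy it
releases pays for the surface it creates. Francfort and Marigo \cite{FM} turned
this principle into an evolution problem for a displacement $u(t)$ and a crack
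$\Gamma(t)$ whose path is unknown. They ask that
\begin{itemize}
\item[(a)] at no time can the energy be lowered by changing the displacement and
enlarging the crack;
\item[(b)] the crack never heals;
\item[(c)] the change of the total energy is the work of the boundary load.
\end{itemize}
Solutions are constructed by minimizing at discrete times and refining the time
step. The main difficulty is to retain (a) in the limit.

\subsection*{Earlier existence results}

Dal Maso and Toader \cite{DT}, for antiplane shear, and Chambolle \cite{Ch}, for
planar elasticity, solved the problem for cracks with a bounded number of
connected components. Francfort and Larsen \cite{FL} removed this restriction in
the antiplane case. Their \emph{jump transfer lemma} moves the discontinuities of
a competitor from the limiting crack onto the approximating cracks. Dal Maso,
Francfort and Toader \cite{DFT} extended the method to finite elasticity. For
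linearized elasticity with arbitrary cracks, existence was proved by Friedrich
and Solombrino \cite{FS} in dimension two, in Dal Maso's space $GSBD$ \cite{DM}.
This is the theorem we reprove.

\subsection*{The obstacles in linearized elasticity}

The energy controls only the symmetric part $e(u)$ of the gradient. This has two
consequences. First, there is no maximum principle, so that sequences with
bounded energy need not be compact. Second, jump transfer requires a surface that
separates the two sides of the limiting crack and lies almost entirely in the
approximating crack. In \cite{FL} it is a level set, selected by the coarea
formula, and there is no such formula for $e(u)$.

In \cite{FS} both problems are solved by means of Friedrich's piecewise Korn
inequality \cite{Fr}, a deep planar result with a long proof. The inequality is
then sharpened, adapted to boundary data, and combined with a density theorem and
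an approximation by $SBV$ functions. The compactness problem has since been
settled in all dimensions by Chambolle and Crismale \cite{CC}, see also
\cite{AT}, and Korn inequalities are available when the jump set is small
\cite{CCF,CFI,CCS}. For jump transfer, where the jump set is not small, we know of
no substitute for \cite{Fr}. Recent accounts describe both that inequality and
the existence theorem as confined to the plane; see the introductions of
\cite{La} and \cite{CF}.

\subsection*{The present paper}

We prove the existence theorem (Theorem \ref{th:main}) for every $N\ge2$ without
estimating the gradient of the displacement. We use no Korn inequality, no
density theorem and none of the results of \cite{Fr,FS,CC}. Apart from textbook
geometric measure theory, the only input is the basic theory of $GSBD$ in
\cite{DM}, recalled in Section \ref{sec:pre}.

Everything rests on Theorem \ref{th:sep}, which separates $\{|u|\le\tau\}$ from
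$\{|u|>\Lambda\tau\}$ with little new surface when $\Lambda$ is large. Its proof
combines two observations. The first is that every infinitesimal rigid motion $a$
satisfies
\[
\int_{B_r}|\nabla\log(1+|a|)|\dd x\le Cr^{N-1},
\]
however large its rotation. To apply the coarea formula to a logarithm of the
displacement, it is therefore enough to \emph{count} the rigid motions that occur
in $u$, with weight $r^{N-1}$ for one that occurs at scale $r$. The second is that
they can be counted with lines. If many long segments leave a cube without
meeting the crack, the rigid motion of that cube is shared by a cube of twice the
size, and it need not be counted. Otherwise, most lines through the cube are
blocked on both sides, and the total weight of such cubes is bounded by the
energy.

Several ingredients are borrowed. The way a rigid motion is attached to a cube of
small energy, through segments to the vertices of a simplex, is that of
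Chambolle, Conti and Francfort \cite{CCF}. Iteration over dyadic scales is also
central in \cite{Fr,CCS}, and our stopping time is of the kind used by David and
Semmes \cite{DS}. Bounding a sum over all scales by counting intervals on lines is
an idea of Cheeger, Kleiner and Naor \cite{CKN}, and rays that avoid the crack are
used by Labourie \cite{La} in regularity theory. Once the separating surfaces are
available, we transfer the jump as in \cite{FL}, with Nitsche's reflection
\cite{Ni} as in \cite{FS}. The time discretization follows \cite{FL,DFT}. What is
new, to our knowledge, is Theorem \ref{th:sep} with its proof, and the existence
theorem for $N\ge3$.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and rigid motions}

Throughout, $N\ge2$. We write $|E|$ for the Lebesgue measure of $E$ and
$\partial^*E$ for its essential boundary, and refer to \cite{AFP} for $BV$
functions and rectifiable sets. Inclusions and identities between sets of finite
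$\hn$-measure are meant up to $\hn$-negligible sets. Unless stated otherwise,
$c$ and $C$ are positive constants depending only on $N$.

A \emph{rigid motion} is a map $a(x)=Ax+b$ with $A$ skew-symmetric. It satisfies
\begin{equation}\label{eq:rigid}
(a(y)-a(x))\cdot(y-x)=0\qquad\text{for all }x,y\in\R^N.
\end{equation}

\begin{lemma}\label{le:elem}
{\rm(i)} Let $Q\subset\R^m$ be a cube, $S\subset Q$ with $|S|\ge\kappa|Q|>0$, and
$p$ a polynomial of degree at most two. Then
$\sup_Q|p|\le C(m,\kappa)\sup_S|p|$.

{\rm(ii)} For every rigid motion $a$ and every ball $B$ of radius $r$,
\[
\int_B\frac{|\nabla a|}{1+|a|}\dd x\le Cr^{N-1}.
\]
\end{lemma}

\begin{proof}
(i) We may fix $Q$. If the claim failed, a normalized sequence of polynomials
would converge to a nonzero polynomial vanishing on a set of measure at least
$\kappa|Q|$.

(ii) Let $A=\nabla a\ne0$. There is an invariant plane on which $A$ acts as a
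rotation by a right angle, multiplied by the operator norm $\|A\|$. If $\pi$ is
the orthogonal projection onto it, then
$|a(x)|\ge|\pi a(x)|=\|A\|\,|\pi x-p|$ for a point $p$ of the plane. Finally,
$\int_B|\pi x-p|^{-1}\dd x\le Cr^{N-1}$.
\end{proof}

\subsection{Function spaces}

Let $U\subset\R^N$ be open. The space $GSBD(U)$ is defined in \cite{DM} through
the slices $t\mapsto u(y+t\xi)\cdot\xi$, where $\xi\in S^{N-1}$ and
$y\in\xi^\perp$. We denote by $e(u)$ the approximate symmetric gradient and by
$J_u$ the jump set. The vector space
\[
GSBD^2(U)=\{u\in GSBD(U):\ e(u)\in L^2,\ \hn(J_u)<\infty\}
\]
contains $H^1(U;\R^N)$ when $U$ is bounded, and $H^1$ fields have negligible jump
set. We use the following properties of $u\in GSBD^2(U)$.

\begin{itemize}
\item[(G1)] $J_u$ is countably $\hn$-rectifiable. If $\Sigma\subset U$ is any
such set, $u$ has one-sided approximate limits $u^\pm\in\R^N$ at $\hn$-a.e.\
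point of $\Sigma$, and $J_u\cap\Sigma$ is the set where $[u]:=u^+-u^-$ is not
zero \cite[Theorems 5.2 and 6.2]{DM}.
\item[(G2)] For every $\xi$ and a.e.\ $y\in\xi^\perp$, the slice belongs to
$SBV_{\rm loc}$, has approximate derivative $e(u)\xi\cdot\xi$, and jumps only at
points of $J_u$ \cite[Theorems 8.1 and 9.1]{DM}.
\item[(G3)] If $U$ is bounded and Lipschitz and $E\subset U$ has finite
perimeter, then $u\chi_E\in GSBD^2(\R^N)$, with strain $\chi_Ee(u)$ and jump set
in $J_u\cup\partial^*E$. If $A$ is an invertible matrix, $x\mapsto A^Tu(Ax+b)$ is
of class $GSBD^2$, with strain $A^Te(u)(Ax+b)A$.
\end{itemize}
The two statements in (G3) are read off from the slices: almost every slice of
$E$ is a finite union of intervals with endpoints in $\partial^*E$, and affine
maps send lines to lines.

\begin{theorem}[{\cite[Theorem 11.3]{DM}}]\label{th:DM}
Let $U$ be bounded and let $u_n\in GSBD^2(U)$ satisfy
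\[
\sup_n\big(\|e(u_n)\|_{L^2}+\hn(J_{u_n})\big)<\infty,\qquad
\lim_{s\to\infty}\limsup_{n\to\infty}|\{|u_n|>s\}|=0.
\]
Then a subsequence converges in measure to some $u\in GSBD^2(U)$, with
$e(u_n)\wto e(u)$ in $L^2$ and $\hn(J_u)\le\liminf_n\hn(J_{u_n})$.
\end{theorem}

We call the second hypothesis \emph{tightness}. It is equivalent to the one in
\cite{DM}, that $\int\psi(|u_n|)\dd x$ be bounded for some continuous increasing
function $\psi$ tending to infinity. Sequences that converge in measure are tight.

\section{The model and the main theorem}

Let $\Omega\subset\Omega'$ be bounded Lipschitz domains in $\R^N$. The body
occupies $\Omega$, and the Dirichlet part of its boundary is
$\partial_D\Omega=\Omega'\cap\partial\Omega$. The load
$g\in W^{1,1}_{\rm loc}([0,\infty);H^1(\R^N;\R^N))$ is imposed on
$D:=\Omega'\setminus\overline\Omega$, so that a crack along $\partial_D\Omega$ has
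to be paid for. The admissible displacements at time $t$ are
\[
\A(t):=g(t)+\V,\qquad\V:=\{z\in GSBD^2(\Omega'):\ z=0\text{ a.e.\ in }D\}.
\]
Given a symmetric positive definite tensor $\C$ on $\R^{N\times N}_{\rm sym}$,
the elastic energy is
\[
W(v):=\frac12\int_\Omega\C e(v):e(v)\dd x,
\]
and $\langle\cdot,\cdot\rangle$ is the scalar product of
$L^2(\Omega;\R^{N\times N}_{\rm sym})$. A \emph{crack} is a countably
$\hn$-rectifiable subset of $\Omega'\cap\overline\Omega$ of finite measure. A pair
$(u,\Gamma)$ is \emph{stable at time $t$} if $u\in\A(t)$, $\Gamma$ is a crack
containing $J_u$, and
\begin{equation}\label{eq:stable}
W(u)\le W(v)+\hn(J_v\setminus\Gamma)\qquad\text{for all }v\in\A(t).
\end{equation}
In particular $W(u)\le W(g(t))$.

\begin{theorem}\label{th:main}
Let $N\ge2$. There exist displacements $u(t)\in\A(t)$ and cracks $\Gamma(t)$,
$t\ge0$, with the following properties.
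\begin{itemize}
\item[\rm(i)] $\Gamma(t)$ is nondecreasing in $t$.
\item[\rm(ii)] $u(0)$ minimizes $W(v)+\hn(J_v)$ in $\A(0)$, and
$\Gamma(0)=J_{u(0)}$.
\item[\rm(iii)] For every $t$ we have $J_{u(t)}\subset\Gamma(t)$, and $u(t)$
minimizes $W(v)+\hn(J_v\setminus\Gamma(t))$ in $\A(t)$.
\item[\rm(iv)] With $\sigma(t):=\C e(u(t))$, the energy
$\E(t):=W(u(t))+\hn(\Gamma(t))$ satisfies
\[
\E(t)=\E(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s
\qquad\text{for all }t\ge0.
\]
\item[\rm(v)] For every countable dense set $I\subset[0,\infty)$ containing $0$
and every $t\ge0$,
\[
\Gamma(t)=\bigcup\nolimits_{s\in I,\ s\le t}J_{u(s)}.
\]
\end{itemize}
\end{theorem}

For $N=2$ this is \cite[Theorem 3.1]{FS}; the additional assumption made there,
that $D$ is Lipschitz, is not needed. The same evolution serves for all sets $I$.
If one $I$ is prescribed, the identity in (v) can be made exact by changing each
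$\Gamma(t)$ by a negligible set.

\section{A separation theorem in GSBD}\label{sec:sep}

This section contains the main step of the paper.

\begin{theorem}\label{th:sep}
For all $M,\eta>0$ there is $\Lambda=\Lambda(N,M,\eta)\in\N$ with the following
property. Let $Q$ be an open cube of side $r$, let $\tau\ge r^{1/2}$, and let
$u\in GSBD^2(Q)$ satisfy
\[
\int_Q|e(u)|^2\dd x+\hn(J_u)\le Mr^{N-1}.
\]
Then there is a set $E\subset Q$ of finite perimeter, containing almost every
point of $\{|u|\le\tau\}$, such that
\[
|E\cap\{|u|>\Lambda\tau\}|\le\eta r^N,\qquad
\hn\big((Q\cap\partial^*E)\setminus J_u\big)\le\eta r^{N-1}.
\]
\end{theorem}

The statement is invariant under rotations and under the scaling
$u\mapsto r^{-1/2}u(x_0+r\,\cdot)$. We may thus take the cube to be the interior
of $Q_0:=[0,1)^N$, and $\tau\ge1$. We extend $u$ by zero and replace $M$ by
$M+2N$. For the rest of the section, $u\in GSBD^2(\R^N)$ is fixed and
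\[
\lambda(B):=\int_B|e(u)|^2\dd x+\hn(J_u\cap B),\qquad\lambda(\R^N)\le M.
\]
\emph{Dyadic cubes} are half-open and have side at most $1$. The side and the
center of $Q$ are denoted by $\ell_Q$ and $x_Q$.

\subsection{Free segments}

On each line $l$ consider the measure
\[
\lambda_l(B):=\int_{B\cap l}|e(u)|^2\dd\mathcal H^1+\#(J_u\cap B\cap l).
\]
By Fubini's theorem and the area formula, for every $\xi\in S^{N-1}$ and every
Borel set $B$,
\begin{equation}\label{eq:lines}
\int_{\xi^\perp}\lambda_{y+\R\xi}(B)\dd\hn(y)\le\lambda(B).
\end{equation}
A pair of points $(x,y)$ is \emph{free} if the open segment joining them has
$\lambda_l$-measure less than $1$, where $l$ is the line through them. We set
\[
\rho(x,\xi):=\sup\{t>0:\ (x,x+t\xi)\text{ or }(x,x-t\xi)\text{ is free}\}.
\]

\begin{lemma}\label{le:free}
{\rm(i)} Almost every free pair $(x,y)$ satisfies
\begin{equation}\label{eq:free}
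|(u(y)-u(x))\cdot(y-x)|\le|y-x|^{3/2}.
\end{equation}

{\rm(ii)} For a dyadic cube $Q$, the pairs in $Q\times Q$ that are not free have
measure at most $C\ell_Q^{N+1}\lambda(Q)$.

{\rm(iii)} For every $\xi\in S^{N-1}$ we have
$\int_{\R^N}\rho(x,\xi)^{-1}\dd x\le2M$.
\end{lemma}

\begin{proof}
(i) The segment between a free pair does not meet $J_u$. Apply (G2) and the
Cauchy--Schwarz inequality.

(ii) Fix $v\in\R^N$. By \eqref{eq:lines}, the integral over $x\in Q\cap(Q-v)$ of
the $\lambda_l$-measure of the segment from $x$ to $x+v$ is at most
$|v|\lambda(Q)$. Use Chebyshev's inequality and integrate over
$|v|\le\sqrt N\ell_Q$.

(iii) Identify a line $l$ parallel to $\xi$ with $\R$, and suppose that
$m:=\lambda_l(l)$ is finite. Put $t_0=-\infty$ and
$t_{j+1}=\sup\{t>t_j:\lambda_l((t_j,t))<1\}$. If $t_{j+1}$ is finite, then
$\lambda_l((t_j,t_{j+1}])\ge1$. Hence at most $m$ of the $t_j$ are finite. Any two
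points of $(t_j,t_{j+1})$ form a free pair. On such an interval $\rho$ is thus at
least half the length, and $\rho=\infty$ if the interval is unbounded. It follows
that $\int_l\rho^{-1}\le2m$, and we conclude by \eqref{eq:lines}.
\end{proof}

\subsection{Cubes with small energy}

Let $\eps=\eps(N)>0$ be the constant fixed in the next proof. A dyadic cube $Q$ is
\emph{good} if $\lambda(Q)\le\eps\ell_Q^{N-1}$, and \emph{bad} otherwise. For a
good cube $Q$, let $G_Q$ be what remains of $Q$ after all its bad dyadic subcubes
have been removed.

\begin{lemma}\label{le:good}
To every good cube $Q$ one can assign a rigid motion $a_Q$ in such a way that
\begin{itemize}
\item[\rm(i)] $|G_Q|\ge\frac12|Q|$ and $\hn(\partial^*G_Q)\le4N\ell_Q^{N-1}$;
\item[\rm(ii)] $|a_Q-a_{\hat Q}|\le C_0\ell_Q^{1/2}$ on $Q$, if the dyadic parent
$\hat Q$ of $Q$ is good;
\item[\rm(iii)] $|u-a_Q|\le C_0\ell_Q^{1/2}$ a.e.\ on $G_Q$.
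\end{itemize}
Here $C_0$ depends only on $N$.
\end{lemma}

\begin{proof}
The maximal bad subcubes $B$ of $Q$ are disjoint, so that
$\sum_B\ell_B^{N-1}\le\lambda(Q)/\eps\le\ell_Q^{N-1}$. Since
$\ell_B\le\ell_Q/2$, this gives (i).

Next we find a rigid motion $a_Q$ with
\begin{equation}\label{eq:most}
|u-a_Q|\le C\ell_Q^{1/2}\quad\text{on }S_Q\subset Q,\qquad
|Q\setminus S_Q|\le2^{-N-2}|Q|.
\end{equation}
By scaling, let $\ell_Q=1$. Choose $x_0,\dots,x_N$ at random in small fixed balls
around the vertices of a nondegenerate simplex in $Q$. By Lemma
\ref{le:free}(i),(ii), the probability that some pair $(x_i,x_j)$ violates
\eqref{eq:free} is at most $C\eps$. The same bound holds for the expected measure
of the set of $y\in Q$ such that some pair $(x_i,y)$ violates it. For $\eps$ small
we can therefore fix the $x_i$ so that \eqref{eq:free} holds for all $(x_i,x_j)$,
and for all $(x_i,y)$ with $y$ in a set $S_Q$ of the required measure.

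Let $x\mapsto u(x_0)+A(x-x_0)$ be the affine map that agrees with $u$ at the
$x_i$. Then $|A(x_i-x_j)\cdot(x_i-x_j)|\le C$, so the symmetric part of $A$ is
bounded by $C$, by polarization. Discarding it, we obtain a rigid motion $a_Q$
with $|u(x_i)-a_Q(x_i)|\le C$. For $y\in S_Q$, \eqref{eq:rigid} and
\eqref{eq:free} now give $|(u(y)-a_Q(y))\cdot(y-x_i)|\le C$ for all $i$. Taking
differences, $|(u(y)-a_Q(y))\cdot(x_i-x_0)|\le C$, which proves \eqref{eq:most}.

If $\hat Q$ is good, then $|S_Q\cap S_{\hat Q}|\ge\frac12|Q|$, and (ii) follows
from Lemma \ref{le:elem}(i). Finally, let $x\in G_Q$ be a point of approximate
continuity of $u$. The dyadic cubes $Q=Q^0\supset Q^1\supset\cdots$ containing $x$
are all good. By \eqref{eq:most}, $|a_{Q^j}-u(x)|\le o(1)$ on half of $Q^j$, hence
on all of $Q^j$ by Lemma \ref{le:elem}(i). Thus $a_{Q^j}(x)\to u(x)$, and (iii)
follows by summing (ii) along the sequence.
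\end{proof}

Let $Z_k$ be the union of the bad cubes of side at most $2^{-k}$. Its complement
is the union of the sets $G_Q$ over the good cubes of side $2^{-k}$. The maximal
cubes $B$ in the definition of $Z_k$ are disjoint and satisfy
$\ell_B^{N-1}\le\lambda(B)/\eps$. Hence, if $U$ is open and $U_k$ is its
$\sqrt N2^{-k}$-neighborhood,
\begin{equation}\label{eq:Z}
|Z_k\cap U|\le C2^{-k}\lambda(U_k),\qquad
\hn(\partial^*Z_k\cap U)\le C\lambda(Z_k\cap U_k).
\end{equation}
In particular $|Z_k|\to0$.

A \emph{top} is a good cube that has side $1$ or has a bad parent. A point
$x\notin Z_k$ belongs to $G_T$ for exactly one top $T$, namely the largest cube
containing $x$ such that it and all smaller dyadic cubes containing $x$ are good.
Thus the sets $G_T$ are pairwise disjoint, and those with $\ell_T\ge2^{-k}$ form a
partition of $\R^N\setminus Z_k$. Let $\mathcal T$ be the family of tops contained
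in $Q_0$. There are at most $CM\ell^{1-N}$ tops of a given side $\ell<1$, because
their parents are bad. Consequently
\begin{equation}\label{eq:tops}
\sum\nolimits_{T\in\mathcal T}\ell_T^{N-1/2}\le C(1+M).
\end{equation}

\subsection{Counting the rigid motions}

The sum in \eqref{eq:tops} may diverge with the exponent $N-1$. The next lemma
shows that it converges if we keep only the cubes at which a new rigid motion
appears.

\begin{lemma}\label{le:roots}
For every $K\ge1$ there are $L\ge3\sqrt N$ and $C_1$, depending only on $N$ and
$K$, with the following property. Call a good cube $Q'$ a \emph{successor} of the
good cube $Q$ if
\[
\ell_{Q'}=2\ell_Q,\qquad|x_{Q'}-x_Q|\le2L\ell_Q,\qquad
|a_{Q'}-a_Q|\le C_1\ell_Q^{1/2}\ \text{ on }Q.
\]
Let $\mathcal R$ be the family of good cubes $R$ with $\ell_R<1$ that have no
successor and satisfy $\lambda(B_{2L\ell_R}(x_R))\le K(4L\ell_R)^{N-1}$. Then
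\[
\sum\nolimits_{R\in\mathcal R}\ell_R^{N-1}\le8LM.
\]
\end{lemma}

\begin{proof}
We take $C_1\ge C_0$. A good parent is then a successor, so every
$R\in\mathcal R$ is a top and the sets $G_R$ are disjoint. Let $\mathrm d\xi$ be
the uniform probability measure on $S^{N-1}$. We claim that, for $R\in\mathcal R$
and $\ell=\ell_R$,
\begin{equation}\label{eq:blocked}
\rho(x,\xi)\le L\ell\quad\text{on at least half of }G_R\times S^{N-1}.
\end{equation}
Since $|G_R|\ge\ell^N/2$, the claim implies the lemma: by Lemma
\ref{le:free}(iii),
\[
\sum_{R\in\mathcal R}\frac{\ell_R^{N-1}}{4L}
\le\sum_{R\in\mathcal R}\int_{G_R}\int_{S^{N-1}}\frac{\mathrm d\xi\dd x}{\rho(x,\xi)}
\le2M.
\]

Suppose that \eqref{eq:blocked} fails. Then $(x,x+L\ell\xi)$ is free on at least a
quarter of $G_R\times S^{N-1}$. By polar coordinates, the set $P$ of free pairs
$(x,y)$ with $x\in G_R$ and $|y-x|<L\ell$ has measure at least $cL^N\ell^{2N}$.
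Let $2^{-k}=2\ell$. By \eqref{eq:Z} and the bound on
$\lambda(B_{2L\ell}(x_R))$, the pairs in $P$ with $y\in Z_k$ have measure at most
$CKL^{N-1}\ell^{2N}$. We fix $L$ so large that this is less than
$\frac c2L^N\ell^{2N}$. For each remaining pair, $y$ belongs to $G_{Q'}$ for a
good cube $Q'$ of side $2\ell$ with $|x_{Q'}-x_R|\le2L\ell$. There are at most
$CL^N$ such cubes. For one of them, therefore,
\[
P':=P\cap(G_R\times G_{Q'})\quad\text{has measure at least }c'\ell^{2N},
\qquad c'=c'(N)>0.
\]
Put $a=a_R-a_{Q'}$. By \eqref{eq:rigid}, \eqref{eq:free} and Lemma
\ref{le:good}(iii), almost every $(x,y)\in P'$ satisfies
\[
|a(x)\cdot(y-x)|=|(a_R(x)-a_{Q'}(y))\cdot(y-x)|\le C(N,L)\,\ell^{3/2}.
\]
Now $a(x)\cdot(y-x)$ is a polynomial of degree at most two in $(x,y)$. By Lemma
\ref{le:elem}(i), the same bound, with a larger $C(N,L)$, holds on the whole cube
of $\R^{2N}$ with center $(x_R,x_R)$ and side $8L\ell$. Taking $x\in R$ and
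$y=x+\ell\xi$ with arbitrary $\xi\in S^{N-1}$, we find
$|a|\le C(N,L)\ell^{1/2}$ on $R$. If $C_1$ is at least this last constant, $Q'$ is
a successor of $R$, a contradiction.
\end{proof}

\begin{lemma}\label{le:log}
Let $K\ge1$ and
$X:=\{x:\ \lambda(B_r(x))>Kr^{N-1}\text{ for some }r>0\}$. Then
\[
\sum_{T\in\mathcal T,\ T\not\subset X}\ \int_{G_T}\frac{|\nabla a_T|}{1+|a_T|}\dd x
\le C(N,M,K).
\]
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $N$, $M$ and $K$. Starting from a top $T$ in the
sum, pass from each cube to one of its successors for as long as possible. This
yields a finite chain $T=Q^0,Q^1,\dots,Q^m=:R(T)$ with sides $\ell_j=2^j\ell_T$.
By induction, $T\subset B_{2L\ell_j}(x_{Q^j})$ for all $j$. Since $T$ contains a
point outside $X$, the last cube $R=R(T)$ either belongs to $\mathcal R$ or is one
of the at most $C$ unit cubes within distance $2L$ of $Q_0$. By Lemma
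\ref{le:roots}, the family $\mathcal R'$ of all these last cubes satisfies
$\sum_{R\in\mathcal R'}\ell_R^{N-1}\le C$.

The affine map $a_{Q^{j+1}}-a_{Q^j}$ is bounded by $C_1\ell_j^{1/2}$ on $Q^j$.
Hence its gradient is bounded by $C\ell_j^{-1/2}$, and its values on $T$ by
$C\ell_j^{1/2}$. Summing the two geometric series, we get
$|\nabla a_T-\nabla a_R|\le C\ell_T^{-1/2}$, and $|a_T-a_R|\le C$ on $T$. Thus
\[
\frac{|\nabla a_T|}{1+|a_T|}\le C\ell_T^{-1/2}+C\,\frac{|\nabla a_R|}{1+|a_R|}
\qquad\text{on }T.
\]
The sets $G_T$ with $R(T)=R$ are disjoint and lie in $B_{2L\ell_R}(x_R)$. By Lemma
\ref{le:elem}(ii) and \eqref{eq:tops}, the sum in the statement is at most
$C\sum_{T\in\mathcal T}\ell_T^{N-1/2}+C\sum_{R\in\mathcal R'}\ell_R^{N-1}\le C$.
\end{proof}

\subsection{Proof of the separation theorem}

\begin{proof}[Proof of Theorem \ref{th:sep}]
We write $Q$ for the interior of $Q_0$.

\step{Step 1 (A logarithm of the displacement).}
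By Vitali's covering lemma, the set $X$ of Lemma \ref{le:log} is contained in a
union $X'$ of balls whose radii satisfy $\sum_ir_i^{N-1}\le CM/K$. We fix
$K=K(N,M,\eta)$ so large that
\[
|X'|\le\eta,\qquad\hn(\partial^*X')\le\eta/2.
\]
The field $w:=\sum_{T\in\mathcal T}\chi_{G_T}a_T$ satisfies $|u-w|\le C_0$ a.e.\
in $Q$, by Lemma \ref{le:good}(iii). For a number $\Theta>0$ to be chosen later,
set
\[
f(s):=\min\Big\{\Theta,\ \log^+\frac{1+s}{1+\tau+C_0}\Big\},\qquad
F:=\chi_{Q\setminus X'}\,f(|w|).
\]
Note that $0\le f'(s)\le(1+s)^{-1}$. We will show that $F\in BV(Q)$ and
\begin{equation}\label{eq:DF}
|DF|(Q\setminus J_u)\le C_*+\Theta\eta/2,
\end{equation}
where $C_*=C_*(N,M,K)>0$ does not depend on $\Theta$ or $\tau$.

\step{Step 2 (Proof of \eqref{eq:DF}).}
The function $F_k:=F\chi_{Q\setminus Z_k}$ is the finite sum of the terms
$\chi_{G_T\setminus X'}f(|a_T|)$ with $T\in\mathcal T$ and $\ell_T\ge2^{-k}$.
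Hence $F_k\in SBV(Q)$, and $\int_Q|\nabla F_k|\dd x\le C(N,M,K)$ by Lemma
\ref{le:log}. All jumps of $F_k$ have height at most $\Theta$.

Consider the jump points outside $\partial^*X'\cup\partial^*Z_k\cup J_u$. By the
structure of Caccioppoli partitions \cite[Theorem 4.17]{AFP}, $\hn$-a.e.\ such
point $x$ lies on the interface of exactly two sets $G_T$ and $G_{T'}$. By (G1),
$u$ has an approximate limit at $\hn$-a.e.\ such $x$. Lemma \ref{le:good}(iii)
then gives
\[
|[F_k](x)|\le|a_T(x)-a_{T'}(x)|\le C_0\big(\ell_T^{1/2}+\ell_{T'}^{1/2}\big).
\]
By Lemma \ref{le:good}(i) and \eqref{eq:tops}, these jumps contribute at most
$C\sum_T\ell_T^{N-1/2}\le C(1+M)$ to $|DF_k|$. Using \eqref{eq:Z}, we obtain for
every open $U\subset Q$
\[
|DF_k|(U)\le C_*+\Theta\big(\eta/2+C\lambda(Z_k\cap U_k)+\hn(J_u\cap U)\big).
\]
Since $F_k\to F$ in $L^1(Q)$, the choice $U=Q$ shows that $F\in BV(Q)$. Now let
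$S\subset J_u$ be compact and $U=\{x\in Q:\operatorname{dist}(x,S)>\delta\}$. For
large $k$ the set $U_k$ misses $S$, and $\int_{Z_k}|e(u)|^2\dd x\to0$. Letting
$k\to\infty$ and then $\delta\to0$, we find
\[
|DF|(Q\setminus S)\le C_*+\Theta\eta/2+C\Theta\,\hn(J_u\setminus S).
\]
The last term can be made arbitrarily small, and \eqref{eq:DF} follows.

\step{Step 3 (Conclusion).}
Choose $\Theta=2C_*/\eta$, so that $|DF|(Q\setminus J_u)\le\Theta\eta$. By the
coarea formula there is $t\in(0,\Theta)$ for which $E:=\{x\in Q:F(x)\le t\}$ has
finite perimeter and $\hn((Q\cap\partial^*E)\setminus J_u)\le\eta$. Almost
everywhere on $\{|u|\le\tau\}$ we have $|w|\le\tau+C_0$, hence $F=0$. On
$E\setminus X'$ we have $1+|w|\le e^\Theta(1+\tau+C_0)$. As $\tau\ge1$, this gives
$|u|\le\Lambda\tau$ a.e.\ on $E\setminus X'$ for any integer
$\Lambda\ge2e^\Theta(1+C_0)$.
\end{proof}

\section{Jump transfer in GSBD}\label{sec:jump}

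The following terminology is modeled on the $\sigma^p$-convergence of \cite{DFT}.

\begin{definition}
Let $(\Gamma_n)$ be cracks with $\sup_n\hn(\Gamma_n)<\infty$. A field $z\in\V$ is
\emph{carried} by $(\Gamma_n)$ if there are $z_n\in\V$ such that $z_n\to z$ in
measure, $e(z_n)$ is bounded in $L^2$, and $\hn(J_{z_n}\setminus\Gamma_n)\to0$.
\end{definition}

The carried fields form a vector space. A field remains carried if we pass to a
subsequence or enlarge the cracks.

\begin{theorem}\label{th:transfer}
Let $\Gamma$ be the union of the jump sets of countably many fields carried by
$(\Gamma_n)$.
\begin{itemize}
\item[\rm(i)] $\hn(\Gamma)\le\liminf_n\hn(\Gamma_n)$.
\item[\rm(ii)] For every $\phi\in\V$ and $\delta>0$ there are $\phi_n\in\V$ such
that, for infinitely many $n$,
\[
\|e(\phi_n)-e(\phi)\|_{L^2}\le\delta,\qquad
\hn(J_{\phi_n}\setminus\Gamma_n)\le\hn(J_\phi\setminus\Gamma)+\delta.
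\]
\end{itemize}
\end{theorem}

\begin{proof}
\textit{Step 0 (Reduction to one field).}
Let $z,z'\in\V$. The subsets of $J_z\cup J_{z'}$ on which $[z]+\alpha[z']=0$ are
disjoint for different $\alpha\in\R$, so all but countably many are negligible.
By (G1), $J_{z+\alpha z'}=J_z\cup J_{z'}$ for some $\alpha$. Hence any finite union
of jump sets of carried fields is the jump set of one carried field $z$. For such
a field Theorem \ref{th:DM} gives $\hn(J_z)\le\liminf_n\hn(\Gamma_n)$, and (i)
follows. Since $\Gamma$ has finite measure, it is exhausted by finite unions, and
it suffices to prove (ii) for $\Gamma=J_z$.

Let $z_n\to z$ be as in the definition. Passing to a subsequence, we assume that
the measures $B\mapsto\int_B|e(z_n)|^2\dd x+\hn(J_{z_n}\cap B)$ converge weakly$^*$
to a finite measure $\mu$. Put $S=J_\phi\cap J_z$ and fix $\theta\in(0,1/14)$.

\step{Step 1 (Separating the two sides of the crack).}
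Given $x\in S$, we use coordinates $y=(y',y_N)$ centered at $x$ in which the
normal to $J_z$ is the last axis. We write $Q_r=(-r/2,r/2)^N$,
$Q_r^-=Q_r\cap\{y_N<0\}$ and $h=\theta r$. At $\hn$-a.e.\ $x\in S$, both $S$ and
$J_\phi$ have the approximate tangent plane $\{y_N=0\}$, and the upper
$(N-1)$-dimensional density of $\mu$ is finite
\cite[Theorems 2.56 and 2.83]{AFP}. For such $x$ there is $M_x$ such that, for all
small $r$, we have $\overline{Q_r}\subset\Omega'$, $r\le\theta$,
$\mu(\overline{Q_r})<M_xr^{N-1}$, and
\begin{equation}\label{eq:flat}
r^{N-1}\le2\hn(S\cap Q_r),\qquad
\hn\big(J_\phi\cap\overline{Q_r}\cap\{|y_N|\ge h\}\big)\le\theta r^{N-1}.
\end{equation}
If $x\in\Omega$, we also require $Q_r\subset\Omega$. Otherwise
$x\in\partial\Omega$. Discarding a negligible set, we may then assume that
$\partial\Omega$ is differentiable at $x$ with tangent plane $\{y_N=0\}$. We orient
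the last axis so that $D$ lies below. Then $z^-(x)=0$ and, for small $r$,
\begin{equation}\label{eq:bdry}
Q_r\cap\{y_N<-h\}\subset Q_r\cap D\subset\{y_N<h\}.
\end{equation}

Let $\Lambda=\Lambda(N,M_x,\theta^2)$ and $\tau=|[z](x)|/(2\Lambda)$. For
$r\le\tau^2$ small and $n$ large, Theorem \ref{th:sep} applies to $z_n-z^-(x)$ on
$Q_r$. It provides $E_n\subset Q_r$ with
\begin{equation}\label{eq:En}
\{|z_n-z^-(x)|\le\tau\}\cap Q_r\subset E_n,\qquad
\hn\big((Q_r\cap\partial^*E_n)\setminus J_{z_n}\big)\le\theta^2r^{N-1},
\end{equation}
and $|z_n-z^-(x)|\le\frac12|[z](x)|$ on $E_n$ outside a set of measure
$\theta^2r^N$. Now $\tau$ does not depend on $r$, the field $z$ has the one-sided
approximate limits $z^\pm(x)$, and $z_n\to z$ in measure. Hence, for all small $r$
and all $n$ large enough depending on $r$,
\[
|E_n\triangle Q_r^-|\le2\theta^2r^N.
\]
By Fubini's theorem there is $s=s_n\in(h,2h)$ such that
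\begin{equation}\label{eq:sections}
\begin{split}
\Sigma_n:={}&\{y\in Q_r:\ y_N=s,\ E_n\text{ does not have density $0$ at }y\}\\
&\cup\{y\in Q_r:\ y_N=-s,\ E_n\text{ does not have density $1$ at }y\}
\end{split}
\end{equation}
satisfies $\hn(\Sigma_n)\le2\theta r^{N-1}$.

\step{Step 2 (Moving the jump).}
Let $A_k=\operatorname{diag}(1,\dots,1,-k)$. On the slab
$P=Q_r\cap\{|y_N|<2h\}$ define $\phi^+=\phi$ for $y_N>h$, and
\[
\phi^+(y)=3A_1\phi\big(y',h+(h-y_N)\big)-2A_2\phi\big(y',h+2(h-y_N)\big)
\qquad\text{for }y_N<h.
\]
Only values of $\phi$ in $Q_r\cap\{y_N>h\}$ are used, as $7h<r/2$. Since
$3A_1-2A_2$ is the identity, the two traces of $\phi^+$ on $\{y_N=h\}$ agree.
Define $\phi^-$ symmetrically, from the values of $\phi$ in $Q_r\cap\{y_N<-h\}$.
By (G3) and \eqref{eq:flat}, $\phi^\pm\in GSBD^2(P)$ and
\[
\hn(J_{\phi^\pm})\le C\theta r^{N-1},\qquad
\int_P|e(\phi^\pm)|^2\dd y\le C\int_{Q_r}|e(\phi)|^2\dd y.
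\]
In $Q_r\cap\{|y_N|<s\}$ we set $\phi_n=\phi^-$ on $E_n$ and $\phi_n=\phi^+$ off
$E_n$. Elsewhere we set $\phi_n=\phi$. The jump set of $\phi_n$ in
$\overline{Q_r}$ is contained in the union of
\[
J_\phi\cap\{|y_N|\ge h\},\qquad J_{\phi^+}\cup J_{\phi^-},\qquad
Q_r\cap\partial^*E_n,\qquad\Sigma_n,\qquad\partial Q_r\cap\{|y_N|\le2h\}.
\]
Therefore
\begin{equation}\label{eq:local}
\hn\big((J_{\phi_n}\cap\overline{Q_r})\setminus J_{z_n}\big)\le C\theta r^{N-1},
\qquad\int_{Q_r}|e(\phi_n)|^2\dd y\le C\int_{Q_r}|e(\phi)|^2\dd y.
\end{equation}
The boundary condition is preserved. Indeed, if $x\in\partial\Omega$, then
$\phi^-=0$ by \eqref{eq:bdry}. Moreover $Q_r\cap D\subset E_n$ by \eqref{eq:En},
because $z_n=0=z^-(x)$ on $D$. Thus $\phi_n=0$ on $D$.

\step{Step 3 (Covering).}
The closed cubes $\overline{Q_r}$ constructed above form a fine cover of almost
all of $S$. By \eqref{eq:flat}, any disjoint family of them satisfies
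$\sum_ir_i^{N-1}\le2\hn(S)$. By Vitali's theorem for Hausdorff measures
\cite[Theorem 1.10]{Fa}, finitely many disjoint ones cover $S$ up to a set of
measure $\theta$. Their union $V$ has volume at most $2\theta\hn(S)$. For large
$n$ we perform Step 2 in each of them. The resulting $\phi_n\in\V$ equals $\phi$
outside $V$, and \eqref{eq:local} gives
\begin{gather*}
\|e(\phi_n)-e(\phi)\|_{L^2}^2\le C\int_V|e(\phi)|^2\dd x,\\
\hn(J_{\phi_n}\setminus J_{z_n})\le\hn(J_\phi\setminus J_z)+\theta+C\theta\hn(S).
\end{gather*}
Since $\hn(J_{z_n}\setminus\Gamma_n)\to0$, it remains to take $\theta$ small.
\end{proof}

\section{Compactness and existence of minimizers}

The separation theorem also allows us to cut off the parts of the body on which a
sequence of displacements tends to infinity. This gives the following variant of
the compactness results of \cite{FS,CC}.

\begin{theorem}\label{th:comp}
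Let $t_n\to t$, let $u_n\in\A(t_n)$, and let $\Gamma_n\supset J_{u_n}$ be cracks
such that $W(u_n)+\hn(\Gamma_n)$ is bounded. Then, along a subsequence, there are
sets $E_n$ and a field $u\in\A(t)$ such that $u-g(t)$ is carried by $(\Gamma_n)$
and $\chi_{E_n}e(u_n)\wto e(u)$ in $L^2(\Omega)$. In particular
$W(u)\le\liminf_nW(u_n)$.
\end{theorem}

\begin{proof}
Extend $z_n:=u_n-g(t_n)$ by zero to a fixed cube containing $\overline{\Omega'}$.
Passing to a subsequence, we assume that $p(j):=\lim_n|\{|z_n|>j\}|$ exists for all
$j\in\N$. These numbers decrease to a limit $p_\infty$. For each large integer $k$,
Theorem \ref{th:sep} applies to all the $z_n$ with $\tau=k$, $\eta=1/k$ and one
constant $\Lambda_k$. Choose $n_k>n_{k-1}$ so large that
\[
|\{j<|z_{n_k}|\le\Lambda_kk\}|\le p(j)-p_\infty+1/k\qquad\text{for }j=1,\dots,k,
\]
and let $E_{n_k}$ be the set given by the theorem for $z_{n_k}$. Along this
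subsequence, which we do not relabel,
\[
\limsup_n|E_n\cap\{|z_n|>j\}|\le p(j)-p_\infty\qquad\text{for every }j.
\]
As $g(t_n)\to g(t)$ in $H^1$, the fields $v_n:=u_n\chi_{E_n}$ are tight in
$\Omega'$. They belong to $\A(t_n)$, because $D\subset\{z_n=0\}\subset E_n$.
Moreover $\hn(J_{v_n}\setminus\Gamma_n)\to0$ by (G3). By Theorem \ref{th:DM}, a
subsequence of $(v_n)$ converges to some $u\in\A(t)$, and the fields $v_n-g(t_n)$
show that $u-g(t)$ is carried by $(\Gamma_n)$.
\end{proof}

\begin{corollary}\label{co:min}
If $\Gamma$ is a finite, possibly empty, union of jump sets of fields in $\V$, then
$W(v)+\hn(J_v\setminus\Gamma)$ has a minimizer in $\A(t)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:comp} to a minimizing sequence $(u_n)$, with
$\Gamma_n=\Gamma\cup J_{u_n}$. The fields that define $\Gamma$ are also carried by
$(\Gamma_n)$. Hence $\hn(\Gamma\cup J_u)\le\liminf_n\hn(\Gamma\cup J_{u_n})$ by
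Theorem \ref{th:transfer}(i), and $u$ is a minimizer.
\end{proof}

\begin{corollary}\label{co:stable}
Let $t_n\to t$ and let $(u_n,\Gamma_n)$ be stable at time $t_n$, with
$\hn(\Gamma_n)$ bounded.
\begin{itemize}
\item[\rm(i)] Along a subsequence, $e(u_n)\to e(u)$ strongly in $L^2(\Omega)$ for
some $u\in\A(t)$ such that $u-g(t)$ is carried by $(\Gamma_n)$.
\item[\rm(ii)] Suppose that $u\in\A(t)$ and $e(u_n)\to e(u)$ strongly in
$L^2(\Omega)$. If $\Gamma\supset J_u$ is the union of the jump sets of countably
many fields carried by $(\Gamma_n)$, then $(u,\Gamma)$ is stable at time $t$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\Gamma$ be any countable union of jump sets of carried fields, and let
$v\in\A(t)$. Apply Theorem \ref{th:transfer}(ii) to $\phi=v-g(t)$, and test the
stability of $u_n$ with $g(t_n)+\phi_n$. As $\delta$ is arbitrary,
\begin{equation}\label{eq:limstable}
\liminf_nW(u_n)\le W(v)+\hn(J_v\setminus\Gamma).
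\end{equation}
This proves (ii). For (i), note that $W(u_n)\le W(g(t_n))$ is bounded. Take $u$ and
$E_n$ from Theorem \ref{th:comp}, along a subsequence for which $W(u_n)$
converges. By \eqref{eq:limstable} with $v=u$ and $\Gamma=J_u$,
\[
\lim_nW(u_n)\le W(u)\le\liminf_n\frac12\int_{\Omega\cap E_n}\C e(u_n):e(u_n)\dd x.
\]
Hence $\chi_{E_n}e(u_n)\to e(u)$ and $(1-\chi_{E_n})e(u_n)\to0$ strongly in
$L^2(\Omega)$.
\end{proof}

\section{Proof of the main theorem}

We set $G(t):=\int_0^t\|\dot g(s)\|_{H^1}\dd s$, and $\|\cdot\|$ denotes the norm
of $L^2(\Omega)$. On bounded time intervals, the strains of stable pairs are
uniformly bounded in this norm. The following comparison controls their
dependence on time.

\begin{lemma}\label{le:time}
Let $(u,\Gamma)$ and $(u',\Gamma')$ be stable at times $s$ and $s'$, with
$s\le s'\le T$ and $\Gamma\subset\Gamma'$. Then
\[
\|e(u')-e(u)\|^2\le C_T\big(\hn(\Gamma'\setminus\Gamma)+G(s')-G(s)\big),
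\]
where $C_T$ depends only on $T$, $g$ and $\C$.
\end{lemma}

\begin{proof}
Let $\gamma=g(s')-g(s)$ and $z=u+\gamma-u'\in\V$. Since $J_z\subset\Gamma'$, the
function $\alpha\mapsto W(u'+\alpha z)$ has its minimum at $0$. Hence
$W(z)=W(u+\gamma)-W(u')$. The stability of $u$ gives
$W(u)\le W(u'-\gamma)+\hn(\Gamma'\setminus\Gamma)$. Combining the two,
$W(z)\le\hn(\Gamma'\setminus\Gamma)+C_T\|\gamma\|_{H^1}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textit{Step 1 (Discrete evolutions).}
By Corollary \ref{co:min}, $W(v)+\hn(J_v)$ has a minimizer $u_0$ in $\A(0)$. Let
$\E_0$ be its energy and $\Gamma_0=J_{u_0}$. For $n\in\N$ put $t_i=i2^{-n}$. For
$i\ge1$, let $u_i$ minimize $W(v)+\hn(J_v\setminus\Gamma_{i-1})$ in $\A(t_i)$, and
set $\Gamma_i=\Gamma_{i-1}\cup J_{u_i}$. The pair $(u_i,\Gamma_i)$ is stable at
time $t_i$, since
\[
\hn(J_v\setminus\Gamma_{i-1})\le\hn(J_v\setminus\Gamma_i)
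+\hn(J_{u_i}\setminus\Gamma_{i-1}).
\]
For $t\in[t_i,t_{i+1})$ we write $u^n(t)=u_i$, $\Gamma^n(t)=\Gamma_i$ and
$\sigma^n(t)=\C e(u_i)$. Compare $u_i$ with $u_{i-1}+g(t_i)-g(t_{i-1})$ and sum
over $i$. For every dyadic rational $t\ge0$ we obtain, as $n\to\infty$,
\begin{equation}\label{eq:discrete}
W(u^n(t))+\hn(\Gamma^n(t))\le\E_0
+\int_0^t\langle\sigma^n(s),e(\dot g(s))\rangle\dd s+o(1).
\end{equation}
The remainder is $\sum_{t_i\le t}W(g(t_i)-g(t_{i-1}))$, which tends to zero because
$g$ is absolutely continuous. In particular, the nondecreasing functions
$m_n(t):=\hn(\Gamma^n(t))+G(t)$ are locally uniformly bounded. By Helly's theorem
we may assume that they converge pointwise to a function $m$.

\step{Step 2 (The limit at dyadic times).}
By Corollary \ref{co:stable}(i) and a diagonal argument, there is a subsequence
along which, for every dyadic $t\ge0$, we have $e(u^n(t))\to e(u_*(t))$ strongly,
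where $u_*(t)\in\A(t)$ and $u_*(t)-g(t)$ is carried by $(\Gamma^n(t))$. We take
$u_*(0)=u_0$. Let $\Gamma_*(t)$ be the union of the sets $J_{u_*(s)}$ over dyadic
$s\le t$. For these $s$, the field $u_*(s)-g(s)$ is carried by $(\Gamma^n(t))$ as
well. By Corollary \ref{co:stable}(ii) and Theorem \ref{th:transfer}(i), the pair
$(u_*(t),\Gamma_*(t))$ is stable at time $t$, and
\begin{equation}\label{eq:lsc}
W(u_*(t))+\hn(\Gamma_*(t))\le\liminf_n\big(W(u^n(t))+\hn(\Gamma^n(t))\big).
\end{equation}

\step{Step 3 (The limit at all times).}
Set $u(0)=u_0$ and $\Gamma(0)=\Gamma_0$. For $t>0$ let $\Gamma(t)$ be the union of
the sets $J_{u_*(s)}$ over dyadic $s<t$. Choose dyadic times $s_k<t$ increasing to
$t$. By Corollary \ref{co:stable}(i), after passing to a subsequence,
$e(u_*(s_k))\to e(u(t))$ strongly for some $u(t)\in\A(t)$ such that $u(t)-g(t)$ is
carried by $(\Gamma_*(s_k))_k$. Each field $u_*(s)-g(s)$ with dyadic $s<t$ is
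trivially carried by this sequence too. Theorem \ref{th:transfer}(i) gives
\[
\hn\big(\Gamma(t)\cup J_{u(t)}\big)\le\lim_k\hn(\Gamma_*(s_k))=\hn(\Gamma(t)),
\]
so that $J_{u(t)}\subset\Gamma(t)$. By Corollary \ref{co:stable}(ii),
$(u(t),\Gamma(t))$ is stable at time $t$. This proves (i)--(iii).

The monotone function $t\mapsto\hn(\Gamma(t))$ is left-continuous by construction.
By Lemma \ref{le:time}, $t\mapsto e(u(t))$ is left-continuous in $L^2(\Omega)$,
and continuous outside a countable set.

\step{Step 4 (The upper energy estimate).}
Let $t>0$ be a continuity point of $m$, and let $s_k$ be as in Step 3. Lemma
\ref{le:time}, applied to the discrete evolution, gives
\[
\limsup_n\|e(u^n(t))-e(u(t))\|
\le\big(C_t(m(t)-m(s_k))\big)^{1/2}+\|e(u_*(s_k))-e(u(t))\|.
\]
The right-hand side tends to zero as $k\to\infty$. Thus $\sigma^n(t)\to\sigma(t)$
for a.e.\ $t$, and dominated convergence applies in \eqref{eq:discrete}. For an
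arbitrary $t>0$, we use \eqref{eq:discrete} and \eqref{eq:lsc} at the times $s_k$
and let $k\to\infty$. This yields
\begin{equation}\label{eq:upper}
\E(t)\le\E(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s.
\end{equation}

\step{Step 5 (The lower energy estimate).}
Let $I$ be as in (v), and put
\[
\Gamma_I(t):=\bigcup\nolimits_{s\in I,\ s\le t}J_{u(s)}\subset\Gamma(t),\qquad
\E_I(t):=W(u(t))+\hn(\Gamma_I(t))\le\E(t).
\]
Let $s<s'$ belong to $I$, and let $\gamma=g(s')-g(s)$. We test the stability of
$u(s)$ with $u(s')-\gamma$. Since
$J_{u(s')}\setminus\Gamma(s)\subset\Gamma_I(s')\setminus\Gamma_I(s)$, we find
\[
\E_I(s')-\E_I(s)\ge\langle\sigma(s'),e(\gamma)\rangle-W(\gamma).
\]
For $t\in I$, sum this over a partition of $[0,t]$ with nodes in $I$, and let the
mesh tend to zero. As $\sigma$ is locally bounded and a.e.\ continuous, and
$\E_I(0)=\E(0)$, we obtain
\[
\E_I(t)\ge\E(0)+\int_0^t\langle\sigma(s),e(\dot g(s))\rangle\dd s.
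\]
This inequality extends to every $t>0$, because $W(u(\cdot))$ is left-continuous
and $\Gamma_I$ is nondecreasing. Together with \eqref{eq:upper} and $\E_I\le\E$,
it proves (iv). It also shows that $\hn(\Gamma_I(t))=\hn(\Gamma(t))$, which is (v).
\end{proof}

\end{document}
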